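\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathcal L}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Mean curvature flow of entire graphs]
{Sharp confinable properties for mean curvature flow of entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every locally Lipschitz map $\R^n\to\R^m$ of $2$-dilation at most $1$ generates a smooth graphical mean curvature flow for all positive time. This extends the theorem of Ecker--Huisken to arbitrary codimension, and it fails for every larger bound on the $2$-dilation. We also raise the slope bound of Xin--Yang from $2$ to $3$, show that no larger bound is preserved in general, and obtain long time existence slightly beyond $3$.
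\end{abstract}
\maketitle

\section{Introduction}

We study the mean curvature flow (MCF) starting from the graph of a map $f_0:\R^n\to\R^m$. If $\la_1,\dots,\la_n$ are the singular values of $Df$, the slope and the $2$-dilation of $f$ are
$$\De_f=\prod_i(1+\la_i^2)^{1/2},\qquad |\Lambda^2Df|=\max_{i\ne j}\la_i\la_j ,$$
the latter being $0$ when $n=1$. For $m=1$, Ecker--Huisken \cite{EH1,EH2} proved that every locally Lipschitz entire graph flows smoothly for all time, whatever its growth. In higher codimension, Xin--Yang \cite[Theorems 4.1 and 5.1]{XY1} obtained the confinable property of the condition $\De_f<2$, that is, its preservation under the flow, with curvature estimates which degenerate as $\De_f\to2$.

Two lines of work bear on this result. The first concerns the area-decreasing condition $|\Lambda^2Df|<1$, which is weaker than $\De_f<2$. It was treated on compact manifolds in \cite{TW,TTW}. For entire graphs, long time existence was proved by Lubbe \cite{Lu} for $n=m=2$ and by Savas-Halilaj--Smoczyk \cite{SS} for $m=2$, for uniformly area-decreasing maps with bounded geometry. Wan \cite{Wan} studied local estimates along a given smooth flow. Lipschitz initial values have been treated when the Lipschitz constant is small \cite{W2,KL} and for Lagrangian graphs \cite{CCH,CCY}. The second line starts from the discovery of Jost--Xin--Yang \cite{JXY1,JXY2} that the slope of a minimal graph is subharmonic up to the value $3$. See \cite{DXY,QX} for self-shrinkers and ancient solutions of slope less than $3$, and \cite{DJX} for the flow on bounded domains.

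In this paper we find the optimal constant in both conditions. Every locally Lipschitz $f_0$ with $|\Lambda^2Df_0|\le1$ flows smoothly as a graph for all time and keeps this bound (Theorem \ref{area}). Nothing is assumed about dimension, codimension, growth or curvature. For $m=1$ the hypothesis is empty, and we recover the theorem of \cite{EH2}. In contrast, for all $n,m\ge2$ and $\Lambda>1$ there is a smooth map with bounded derivatives and $2$-dilation at most $\Lambda$ whose flow ceases to be a graph in finite time (Theorem \ref{fold}).

As for the slope, every bound $\De_f\le a$ with $a\le3$ is confinable, Lipschitz initial values are allowed, and the second fundamental form satisfies $|B|^2\le C(n,m)/t$ (Theorem \ref{slope}). For $n\ge3$ and $m\ge2$ no bound $a>3$ is confinable (Theorem \ref{three}). Nevertheless, long time existence and the curvature estimate persist for $a\le3+\ep(n,m)$. We do not determine the largest slope which guarantees long time existence, and we claim uniqueness only for smooth initial values with bounded derivatives.

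\section{Auxiliary functions on Grassmannian manifolds}

We identify a linear map $A:\R^n\to\R^m$ with its graph in the Grassmannian $\mathbf G_{n,m}$. Its Jordan angles with $\R^n$ are $\theta_i=\arctan\la_i$. Put
$$v(A)=\prod_i\sec\theta_i,\qquad B_{JX}=\{A:|\Lambda^2A|<1\}.$$
Thus $\De_f=v(Df)$, and $B_{JX}$ is the convex set of Jost--Xin \cite{JX}, given by $\theta_i+\theta_j<\pi/2$ for $i\neq j$. In this section we may enlarge $\R^m$ and assume $m>n$. The ranges of indices are $1\le i,j,k\le n$ and $1\le\alpha\le m$.

Let $\omega_{i\alpha}$ be the orthonormal coframe of $\mathbf G_{n,m}$ determined by a singular value decomposition of $A$. A smooth $O(n)\times O(m)$-invariant function $\phi$ is an even symmetric function of the $\theta_i$. The roots of $\mathbf G_{n,m}$ are $\theta_i$ and $\theta_i\pm\theta_j$. Where the angles are distinct and nonzero, the standard formula for invariant functions on a symmetric space therefore reads
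\begin{equation}\label{hess}
\begin{split}
\Hess\phi={}&\sum_{i,j}\phi_{ij}\,\omega_{ii}\omega_{jj}
+\sum_{i,\ \alpha>n}\phi_i\cot\theta_i\ \omega_{i\alpha}^2\\
&+\frac12\sum_{i<j}\sum_{\pm}(\phi_i\mp\phi_j)\cot(\theta_i\mp\theta_j)(\omega_{ij}\pm\omega_{ji})^2,
\end{split}
\end{equation}
where $\phi_i=\partial\phi/\partial\theta_i$. For $\phi=v$ this is the formula of \cite{XY2}.

On $B_{JX}$ we define
$$\psi=\Big(v^{1-2n}\prod_{i<j}(1-\la_i^2\la_j^2)\Big)^{1/n^2}.$$
This smooth function is a variant of the monotone quantity of Tsai--Tsui--Wang \cite{TTW}. The sets $\{\psi\ge c\}$, $c>0$, are compact subsets of $B_{JX}$. The evolution inequality for $v^{-1/n}$ which corresponds to the next lemma appears in \cite{Wan}.

\begin{lem}\label{concave}
The functions $v^{-1/n}$ and $\psi$ have nonpositive Hessian on $B_{JX}$.
\end{lem}

\begin{proof}
The first is the geometric mean of the $\cos\theta_i$. The second is the geometric mean of the $n^2$ functions $\cos\theta_i$ and $\cos(\theta_i\pm\theta_j)$, $i<j$. Hence both are concave in $\theta$. A concave, even and symmetric function satisfies $\phi_i\theta_i\le0$ and $(\phi_i\pm\phi_j)(\theta_i\pm\theta_j)\le0$. Since $|\theta_i\pm\theta_j|<\pi/2$, each sum in \eqref{hess} is nonpositive. The remaining points follow by continuity.
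\end{proof}

Let $h=(h_{\alpha,ij})$ be symmetric in $i,j$. If we substitute $\omega_{i\alpha}=h_{\alpha,ik}$ in $v^{-1}\Hess v$ and sum over $k$, we obtain
\begin{equation}\label{Q}
Q=|h|^2+\sum_{i,j,k}\la_i\la_jh_{i,jk}h_{j,ik}+\sum_k\Big(\sum_i\la_ih_{i,ik}\Big)^2 .
\end{equation}
For $L\ge1$ consider the compact set
$$\K_L=\{v\le3\}\cup\{v\le L,\ |\Lambda^2A|\le1\}.$$
The grouping of terms below and the constant $3$ are due to Jost--Xin--Yang \cite{JXY1,JXY2}. We include a proof because we need to know which terms stay coercive on the boundary.

\begin{lem}\label{alg}
On $\K_L$ we have $Q\ge c\sum_{\alpha,j}h_{\alpha,jj}^2$, where $c=c(n,L)>0$.
\end{lem}

\begin{proof}
We have $Q=\sum_{\alpha>n}\sum_{i,j}h_{\alpha,ij}^2+\sum_kI_k+\sum_{i<j<k}J_{ijk}$, where
\begin{align*}
I_k&=(1+\la_k^2)a^2+\sum_{j\ne k}\big[d_jb_j^2+(h_{k,jj}+\la_j\la_kb_j)^2\big]+e^2,\\
J_{ijk}&=2(x^2+y^2+z^2+\la_i\la_jxy+\la_j\la_kyz+\la_k\la_izx).
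\end{align*}
Here $(x,y,z)=(h_{i,jk},h_{j,ki},h_{k,ij})$ and
$$a=h_{k,kk},\quad b_j=h_{j,jk},\quad e=\la_ka+\sum_{j\ne k}\la_jb_j,\quad d_j=2+\la_j^2-\la_j^2\la_k^2 .$$
By compactness it suffices to show that $I_k$ is positive definite and $J_{ijk}\ge0$. Both are clear if $|\Lambda^2A|\le1$, so let $v\le3$.

If all $d_j>0$, then $I_k$ is positive definite. Suppose that $d_j\le0$ for some $j$. Put $s=\la_k^2$, and let $l$ run over the indices other than $j,k$. Then $s>1$ and
$$9\ge(1+s)(1+\la_j^2)\ge\frac{(s+1)^2}{s-1}\ge8 .$$
It follows that $\sum_l\la_l^2\le1/8$ and
$$0\le-\frac{d_j}{\la_j^2}\le s-1-\frac{2(1+s)}{8-s}=\frac{(s-2)(5-s)}{8-s}\le9-6\sqrt2<\frac{12}{23}.$$
In particular $s\le5$, and so $d_l\ge3/2$. The Cauchy--Schwarz inequality gives
$$\la_j^2b_j^2=\Big(e-\la_ka-\sum_l\la_lb_l\Big)^2\le\Big(1+\frac56+\frac1{12}\Big)\Big(e^2+(1+s)a^2+\sum_ld_lb_l^2\Big).$$
The first factor on the right is $23/12$. Thus $I_k$ is again positive definite.

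Let $p_1,p_2,p_3$ be the elementary symmetric functions of $\la_i^2,\la_j^2,\la_k^2$. The determinant of $J_{ijk}$ is $2(4-p_2+p_3)$. Suppose that $v<3$ and $p_2\ge4+p_3$. From $p_1+p_2+p_3<8$ we get $p_1<4-2p_3$, and hence $4p_2-p_1^2>12p_3$. Also $p_1\ge\sqrt{3p_2}>1$. This contradicts Schur's inequality $9p_3\ge p_1(4p_2-p_1^2)$. So the determinant is positive on the connected set $\{v<3\}$. Consequently $J_{ijk}$ is positive definite there, and nonnegative on the closure.
\end{proof}

\section{Evolution equations}

The graphs $M_t$ of $f_t=f(\cdot,t)$ move by mean curvature exactly when
\begin{equation}\label{mcf}
\partial_tf=g^{ij}\partial_i\partial_jf,\qquad g_{ij}=\delta_{ij}+\langle\partial_if,\partial_jf\rangle .
\end{equation}
A \emph{solution with initial value} $f_0$ is continuous for $t\ge0$, smooth for $t>0$, and equal to $f_0$ at $t=0$. It is \emph{global} if it is defined on $\R^n\times[0,\infty)$. We write $F=(x,f)$, and $\De_0$ denotes the Euclidean Laplacian.

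In the coordinates $x$, the heat operator $\frac d{dt}-\De$ of the flow is $\LL=\partial_t-g^{ij}\partial_i\partial_j$. By Wang's theorem \cite{W1}, the Gauss map $\gamma$ satisfies $\LL(\phi\circ\gamma)=-\sum_k\Hess\phi(\gamma_*e_k,\gamma_*e_k)$ for an orthonormal frame $e_k$. Therefore
\begin{equation}\label{evol}
\LL v=-vQ,\qquad\text{and}\qquad \LL\psi\ge0,\quad \LL v^{-1/n}\ge0\quad\text{where }Df\in B_{JX}.
\end{equation}
Here $Q$ is evaluated on the second fundamental form. In coordinates which diagonalize $Df$, and with $\la_\alpha=0$ for $\alpha>n$, its components are
\begin{equation}\label{h}
h_{\alpha,ij}=\big[(1+\la_\alpha^2)(1+\la_i^2)(1+\la_j^2)\big]^{-1/2}\partial_i\partial_jf^\alpha .
\end{equation}
Lemma \ref{alg} thus yields
\begin{equation}\label{lap}
Q\ge c(n,L)|\De_0f|^2\qquad\text{where }Df\in\K_L .
\end{equation}

For any point $p$ we have $\LL(|F-p|^2+2nt)=0$. On any proper flow, graphical or not, the minimum principle then gives
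\begin{equation}\label{dist}
\dist(p,M_0)\le\sqrt{2nt}\qquad\text{for }p\in M_t .
\end{equation}
For graphs this implies
\begin{equation}\label{C0}
|f(x,t)-f_0(x)|\le\sqrt{2nt}+\sup_{|x'-x|\le\sqrt{2nt}}|f_0(x')-f_0(x)| .
\end{equation}

Let $\rho=(4\pi(t_0-t))^{-n/2}\exp\big(-|F-p|^2/4(t_0-t)\big)$ be the backward heat kernel centered at $(p,t_0)$. For $u$ of polynomial growth together with its derivatives, Huisken's formula \cite{H,EH1} states that
\begin{equation}\label{mono}
\frac d{dt}\int_{M_t}u\rho=\int_{M_t}\Big(\LL u-u\Big|H+\frac{(F-p)^\perp}{2(t_0-t)}\Big|^2\Big)\rho .
\end{equation}

We call a smooth map \emph{regular} if each of its derivatives of positive order is bounded. A regular initial value has a short time solution which is regular, uniformly on compact time intervals. This solution continues as long as its derivatives remain bounded (see \cite[Section 2]{SS}). It is unique without any growth condition.

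\begin{lem}\label{unique}
If $\tilde f$ is a regular solution on $[0,T]$, then every solution $f$ on $[0,T]$ with the same initial value equals $\tilde f$.
\end{lem}

\begin{proof}
Put $u=f-\tilde f$ and $E=g^{ij}\langle\partial_iu,\partial_ju\rangle$, where $g$ and $\LL$ belong to $f$. We claim that $|g^{-1}-\tilde g^{-1}|^2\le CE$. This is clear where the largest singular value of $Df$ is at most $1+2\sup|D\tilde f|$. Elsewhere the corresponding singular direction alone gives $E\ge1/8$, while the left side is bounded. Since $\LL u=(g^{ij}-\tilde g^{ij})\partial_i\partial_j\tilde f$, we get
$$\LL|u|^2\le C|u|\sqrt E-2E\le C'|u|^2 .$$
By \eqref{C0}, $u$ is bounded. Apply the maximum principle to $e^{-C't}|u|^2-\delta(|x|^2+2nt)$ and let $\delta\to0$.
\end{proof}

\section{Curvature estimates}

The following interior estimate does not degenerate on the boundary of $\K_L$.

\begin{thm}\label{curv}
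For each $L$ there are a compact neighborhood $\K_L^+$ of $\K_L$ and constants $C_k=C_k(n,m,L)$ with the following property. If $f$ solves \eqref{mcf} on $B_R(x_0)\times(t_0-R^2,t_0]$ and $Df\in\K_L^+$ there, then
$$|D^kf|(x_0,t_0)\le C_kR^{1-k}\qquad\text{for all }k\ge2 .$$
\end{thm}

\begin{proof}
Bounds on $Df$ and $D^2f$ bound $\partial_tf$, so they make $g^{ij}$ H\"older continuous in space and time. Schauder estimates then control all higher derivatives. It is thus enough to treat $k=2$.

Suppose that for every $j$ the estimate with $C_2=j$ fails on the closed $1/j$-neighborhood of $\K_L$. On the cylinder of half the size, maximize the product of $|D^2f|$ and the parabolic distance to the parabolic boundary, and rescale at the maximum point. In the limit we obtain a solution on $\R^n\times(-\infty,0]$ with bounded derivatives and
$$Df\in\K_L,\qquad f(0,0)=0,\qquad|D^2f|(0,0)=1 .$$

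Center $\rho$ at $(0,0)$. As $Df$ is bounded, so is $\int_{M_t}v\rho$. By \eqref{evol} and \eqref{mono} we have $\int_{-\infty}^0\int_{M_t}Q\rho<\infty$. Choose $t_j\to-\infty$ with $|t_j|\int_{M_{t_j}}Q\rho\to0$, and put
$$u_j(x)=|t_j|^{-1/2}f(|t_j|^{1/2}x,t_j).$$
These maps are uniformly Lipschitz, and $u_j(0)$ is bounded by \eqref{C0}. By \eqref{lap}, $\De_0u_j\to0$ in $L^2_{loc}$. Hence $u_j$ is bounded in $W^{2,2}_{loc}$. A subsequence converges locally uniformly, with gradients converging almost everywhere, to a harmonic Lipschitz map. Such a map is affine.

By dominated convergence, $\int_{M_{t_j}}\rho$ tends to the Gaussian area of a plane, which is at most $1$. On the other hand $\int_{M_t}\rho$ is nonincreasing and tends to $1$ as $t\to0$. So it is constant, and \eqref{mono} gives $M_t=\sqrt{-t}\,M_{-1}$. Since the curvature stays bounded as $t\to0$, every $M_t$ is flat. This contradicts $|D^2f|(0,0)=1$.
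\end{proof}

We say that a solution on $\R^n\times(0,T]$ is \emph{controlled} if $Df$ takes its values in one of the sets $\K_L^+$. In that case
\begin{equation}\label{decay}
|D^kf|\le C_kt^{(1-k)/2},\qquad k\ge2 .
\end{equation}
As an application we obtain a maximum principle for Lipschitz initial values.

\begin{lem}\label{trace}
Let $f$ be a solution with locally Lipschitz initial value $f_0$.

{\rm(i)} If $f_0$ is differentiable at $x_0$ and $Df\in\K_L^+$ near $(x_0,0)$, then $Df(x_0,t)\to Df_0(x_0)$ as $t\to0$.

{\rm(ii)} Let $f$ be controlled and $u=\phi(Df)+U(F,t)$. Here $\phi$ is smooth near the closure of the range of $Df$, and $U$ is smooth with derivatives of polynomial growth. If $\LL u\le G$ with $G\ge0$, then for $p\in M_{t_0}$
\begin{equation}\label{max}
u_+(p,t_0)\le\int_{M_0}u_+\rho+\int_0^{t_0}\!\!\int_{M_t}G\rho .
\end{equation}
In particular, if $\LL u\le0$ and $u\le0$ almost everywhere on $M_0$, then $u\le0$.
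\end{lem}

\begin{proof}
(i) Consider $s^{-1}\big(f(x_0+sx,s^2t)-f_0(x_0)\big)$ as $s\to0$. By Theorem \ref{curv} and \eqref{C0}, every sequence of these maps has a subsequence converging, locally smoothly for $t>0$, to a solution with the linear initial value $Df_0(x_0)$. By Lemma \ref{unique} the limit is this linear map. Now evaluate the differentials at $(0,1)$.

(ii) Apply \eqref{mono} on $[\tau,t_0)$ to smooth convex approximations of $u_+$. Then let $\tau\to0$, using (i), Rademacher's theorem and dominated convergence.
\end{proof}

\section{Confinable properties}

We begin with an a priori bound for the slope. It reaches into the range where $v$ is no longer a subsolution.

\begin{lem}\label{apriori}
There is $\ep_1=\ep_1(n,m)>0$ with $\{v\le3+\ep_1\}\subset\K_3^+$ and the following property. If a solution on $\R^n\times(0,T]$ has $v\le3+\ep_1$, and $\De_{f_0}\le a$ almost everywhere, then $v\le a+(a-3)_+$.
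\end{lem}

\begin{proof}
It suffices to treat $a\ge3$. Indeed, once $v\le3$ is known we have $\LL v\le0$, and Lemma \ref{trace} applies to $v-a$.

If no $\ep_1$ works, there are solutions $f^j$ with
$$\sup v=3+\delta_j,\qquad \De_{f_0^j}\le3+\tfrac12\delta_j,\qquad0<\delta_j\to0 .$$
After translating and rescaling we have $f^j(0,1)=0$ and $v(0,1)\ge3+\frac34\delta_j$. By \eqref{decay}, a subsequence converges locally smoothly on $\R^n\times(0,1]$ to a solution with $v\le3=v(0,1)$. The strong maximum principle gives $v\equiv3$, and so $Q\equiv0$. By \eqref{lap} each time slice is harmonic, hence affine. The limit is therefore a fixed linear map $A$ with $v(A)=3$.

Center $\rho$ at $(0,1)$. By \eqref{C0}, $f_0^j\to A$ locally uniformly. Since $\De_{f_0^j}\le v(A)+\delta_j$, it follows that $\limsup\int_{M_0^j}\rho\le1$.

A matrix with $v\le3+\delta_j$ is brought into $\{v\le3\}$ by a scalar factor $1-O(\delta_j)$. So Lemma \ref{alg} shows that along $f=f^j$
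\begin{equation}\label{almost}
v^2Q\ge c|\De_0f|^2-C\delta_j|D^2f|^2 .
\end{equation}
We apply \eqref{max} to $v-3$ and divide by $\delta_j$ to get
$$\frac34\le\frac12+o(1)+CE_j,\qquad E_j=\int_0^1\!\!\int_{M_t^j}|D^2f^j|^2\rho .$$
We reach a contradiction by showing that $E_j\to0$.

For fixed $\tau\in(0,\frac12)$, the contribution of $t\ge\tau$ tends to $0$ by \eqref{decay} and dominated convergence. For $t\le\tau$ we have $\rho\le C\varphi$, where $\varphi=e^{-|x|^2/4}$. Integration by parts and \eqref{decay} give
$$\int\varphi\big(|D^2f|^2-|\De_0f|^2\big)dx\le C\int|D\varphi||Df||D^2f|\,dx\le Ct^{-1/2}.$$
Moreover, since $|H|\le Ct^{-1/2}$,
\begin{align*}
\frac d{dt}\int\varphi v^2dx=\frac d{dt}\int_{M_t}\varphi v
&=\int_{M_t}\Big[\varphi\LL v+v\Big(\frac d{dt}+\De-|H|^2\Big)\varphi\Big]\\
&\le-\int\varphi v^2Q\,dx+Ct^{-1/2}.
\end{align*}
Combine these two inequalities with \eqref{almost}, whose last term is absorbed for large $j$. We find
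$$\int_0^\tau\!\!\int\varphi|D^2f^j|^2dx\,dt\le C\int\varphi\big((3+\delta_j)^2-v(x,\tau)^2\big)dx+C\sqrt\tau .$$
The integral on the right tends to $0$. Thus $\limsup E_j\le C\sqrt\tau$ for every $\tau$.
\end{proof}

Our conditions are not convex in $Df$, so mollification does not preserve them. We mollify only a small multiple of $f_0$, and then use the flow to increase the multiple in finitely many steps.

\begin{lem}\label{boot}
Let $K_0\subset K\subset K'\subset K''\subset\K_L^+$ be compact sets, with $K_0$ star-shaped about $0$ and $K$ in the interior of $K'$. Assume that

{\rm(a)} every regular $f_0$ with $Df_0\in K'$ has a global solution with $Df\in K''$;

{\rm(b)} every solution with $Df\in K''$, and with $Df_0\in K_0$ almost everywhere, has $Df\in K$.

\noindent Then every Lipschitz $f_0$ with $Df_0\in K_0$ almost everywhere has a global solution with $Df\in K$.
\end{lem}

\begin{proof}
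Choose $\delta>0$ such that $\mu K\subset K'$ for $1\le\mu\le1+\delta$. Call $s\in(0,1]$ \emph{good} if $sf_0$ is a uniform limit of regular maps with differentials in $K'$. By mollification, all small $s$ are good.

Let $s$ be good. By (a), \eqref{decay} and \eqref{C0}, the flows of the approximating maps subconverge to a global solution $f$ with initial value $sf_0$ and $Df\in K''$. By (b), $Df\in K$. For $t>0$ the maps $\mu f_t$ are regular and have differentials in $K'$. They converge uniformly to $\mu sf_0$ as $t\to0$. So $\min\{1,(1+\delta)s\}$ is good. After finitely many steps we reach $s=1$, and the corresponding $f$ is the required solution.
\end{proof}

\begin{thm}\label{slope}
There is $\ep=\ep(n,m)>0$ with the following property. Let $f_0:\R^n\to\R^m$ be Lipschitz, with $\De_{f_0}\le a\le3+\ep$ almost everywhere.

{\rm(i)} There is a global solution with initial value $f_0$ such that
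$$\De_{f_t}\le a+(a-3)_+,\qquad|D^kf|\le C_k(n,m)\,t^{(1-k)/2}\quad(k\ge2).$$
In particular, the bound $\De_f\le a$ is preserved for every $a\le3$.

{\rm(ii)} If $f_0$ is smooth, then every smooth properly embedded MCF starting from its graph consists of entire graphs which satisfy these estimates.

{\rm(iii)} If $a\le3$ and $a-\De_{f_0}\ge c\,(1+|x|^2)^{-q}$ with $c,q>0$, then the solutions in {\rm(i)} and {\rm(ii)} satisfy $a-\De_{f_t}\ge c\,(1+|x|^2+2nt)^{-q}$.
\end{thm}

\begin{proof}
(i) Put $\ep=\ep_1/7$. Let $K_0,K,K',K''$ be the sets where $v-3$ is at most $\ep,2\ep,3\ep,6\ep$ respectively. Lemma \ref{apriori} gives (b). Along a regular solution starting in $K'$, the supremum of $v$ is continuous in $t$. By the same lemma it is at most $3+6\ep$ as long as it is at most $3+7\ep$. So the solution stays in $K''$, and it is global by Theorem \ref{curv}. This is (a). Now apply Lemma \ref{boot}, Lemma \ref{apriori} and \eqref{decay}.

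(ii) We use the pseudolocality theorem of Ilmanen--Neves--Schulze \cite[Theorem 1.5]{INS}. It states that for each $\eta>0$ there are $\ep',\delta'>0$, depending also on $n,m$ and a bound for the area ratios, with this property. If at time $t_1$ a smooth embedded flow is a graph with Lipschitz constant less than $\ep'$ in a cylinder $B^n_r\times B^m_r$ centered at one of its points, then for $0\le t-t_1<(\delta'r)^2$ it is a graph with Lipschitz constant less than $\eta$ in the concentric cylinder of radius $\delta'r$. In our case the area ratios of $M_0$ are bounded. By the local area estimate and the monotonicity formula (see \cite[Chapter 4]{E}), so are those of all $M_t$.

Work on a compact time interval. Call $(p,t)$, with $p\in M_t$, \emph{bad} if $T_pM_t$ does not lie in the open subset $\{v<3+\ep_1\}$ of $\mathbf G_{n,m}$. The bad points form a closed set which does not meet $t=0$. Suppose it is nonempty, and let $(p_j,t_j)$ minimize $\sqrt t+|p|/j$ on it. Translate and rescale so that this point becomes $(0,1)$. The resulting flows $M^j_t$ have no bad points with $\sqrt t+|p|/j<1$.

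By \eqref{dist}, $|y|\le C(1+|x|)$ for $(x,y)\in M_t^j$ and $t\le1$. Fix $R$ and $t_1<1$. For large $j$, the part of the flow over $B_R\times[0,t_1]$ projects to this set by a proper local diffeomorphism. There is one sheet at $t=0$, so this part is a graph. By Theorem \ref{curv} and \eqref{dist}, a subsequence converges locally smoothly on $\R^n\times(0,1)$ to a solution with $v\le3+\ep_1$. Its initial value has slope at most $a$, by lower semicontinuity of area. Lemma \ref{apriori} then gives $v\le3+2\ep$ for the limit.

The limit has bounded curvature for $\frac12\le t<1$. Given $\eta$, there is thus $r>0$ such that these time slices are graphs over their tangent planes, in cylinders of radius $2r$, with Lipschitz constant less than $\ep'/2$. Fix $t_1\in(\frac12,1)$ with $2n(1-t_1)<(\delta'r)^2$. By \eqref{dist} there are points $q_j\in M^j_{t_1}$ with $|q_j|<\delta'r$. For large $j$, pseudolocality shows that $T_0M_1^j$ is within $C\eta$ of $T_{q_j}M^j_{t_1}$, and on the latter plane $v\le3+3\ep$. For small $\eta$ this contradicts the badness of $(0,1)$.

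So there are no bad points. The same covering argument shows that each $M_t$ is an entire graph. Lemma \ref{apriori} and \eqref{decay} give the estimates.

(iii) We have $\LL v\le0$ and $\LL(|x|^2+2nt)\ge0$. Hence $u=v-a+c(1+|x|^2+2nt)^{-q}$ satisfies $\LL u\le0$, and Lemma \ref{trace} applies.
\end{proof}

We turn to the $2$-dilation, where the slope may be unbounded.

\begin{thm}\label{area}
Let $f_0:\R^n\to\R^m$ be locally Lipschitz, with $|\Lambda^2Df_0|\le1$ almost everywhere. Then there is a global solution with initial value $f_0$ such that, for all $t>0$,
\begin{equation}\label{grad}
|\Lambda^2Df_t|\le1,\qquad\De_{f_t}(x)\le2^n\esssup_{B_{2\sqrt{nt}}(x)}\De_{f_0}.
\end{equation}
Moreover $|D^kf|(x,t)\le C_kt^{(1-k)/2}$ for $k\ge2$, where $C_k$ depends only on $k,n,m$ and the essential supremum of $\De_{f_0}$ on $B_{3\sqrt{nt}}(x)$.
\end{thm}

\begin{proof}
Assume first that $Df_0\in K_0=\{|A|\le L,\ |\Lambda^2A|\le s\}$ almost everywhere, for some $L$ and some $s<1$. Put
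$$c=\min_{K_0}\psi,\qquad K=\{\psi\ge c\},\qquad K'=K''=\{\psi\ge c/2\}.$$
By \eqref{evol}, $\inf\psi$ does not decrease along a regular solution while $Df$ stays in a compact subset of $B_{JX}$. So a regular solution starting in $K'$ stays there, and it is global by Theorem \ref{curv}. This is (a). Lemma \ref{trace} applied to $c-\psi$ gives (b). Lemma \ref{boot} now provides a global solution with $Df\in K$.

Fix $p=(x_0,f(x_0,t_0))$, and let $S$ be the essential supremum of $\De_{f_0}$ on $B_{2\sqrt{nt_0}}(x_0)$. Following the localization of \cite{EH2}, consider
$$u=S^{-1/n}\Big(1-\frac{|F-p|^2+2nt}{4nt_0}\Big)-v^{-1/n}.$$
Then $\LL u\le0$ by \eqref{evol}, and $u\le0$ almost everywhere on $M_0$. Hence $u(p,t_0)\le0$, which is the slope bound in \eqref{grad}.

In the general case, choose $R_j\to\infty$ such that $f_0$ is differentiable, with $|\Lambda^2Df_0|\le1$, at almost every point of $\partial B_{R_j}$. Let $\pi_j$ be the nearest point projection onto $\overline B_{R_j}$. Since $\pi_j$ is $1$-Lipschitz, the first case applies to $(1-1/j)f_0\circ\pi_j$. On each bounded subset of $\R^n\times[0,\infty)$, \eqref{C0} and \eqref{grad} bound the resulting solutions and their gradients independently of $j$. By Theorem \ref{curv} a subsequence converges locally smoothly for $t>0$. The limit satisfies \eqref{grad}, and it has initial value $f_0$ by \eqref{C0}. The last assertion is Theorem \ref{curv} with $R=\sqrt t$.
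\end{proof}

The maps $(1-t)f_t$, together with \eqref{grad} and Lemma \ref{trace}(i), give an approximation result.

\begin{cor}
Every locally Lipschitz map $\R^n\to\R^m$ of $2$-dilation at most $1$ is a limit of smooth area-decreasing maps, locally uniformly and in $W^{1,q}_{loc}$ for all $q<\infty$.
\end{cor}

\section{Sharpness}

\begin{thm}\label{three}
Let $n\ge3$, $m\ge2$ and $a>3$. There is a regular $f_0$ with $\De_{f_0}\le a$ whose solution satisfies $\De_{f_t}(0)>a$ for all small $t>0$.
\end{thm}

\begin{proof}
Write $a=1+\la^2$ and $z=x_1+ix_2$, and put
$$f_0=\la\sqrt q\,z\,e^{ix_3}\in\CC\subset\R^m,\qquad q=(1+|z|^2/4)^{-1}.$$
This map is regular. Computing in polar coordinates and using $\la^2>2$, we find
\begin{align*}
\De_{f_0}^2&=(1+\la^2q^3)\big(1+\la^2(4-3q)\big)\\
&=a^2-\la^2(1-q)^2\big[\la^2(3q^2+2q+1)-q-2\big]\le a^2 .
\end{align*}
In particular $\De_{f_0}=a+O(|z|^4)$, so $\partial_tv=-vQ$ at $(0,0)$. At this point $\la_1=\la_2=\la$ and the other singular values vanish. By \eqref{h}, the only nonzero components of $h$, up to symmetry, are $h_{2,13}=-h_{1,23}=\la/a$. Now \eqref{Q} gives $\partial_tv=2\la^2(\la^2-2)/a>0$.
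\end{proof}

For the $2$-dilation it is the graphical property itself which is lost.

\begin{thm}\label{fold}
Let $n,m\ge2$ and $\Lambda>1$. There is a regular $f_0:\R^n\to\R^m$ with $|\Lambda^2Df_0|\le\Lambda$ such that \eqref{mcf} has no solution on $\R^n\times[0,1]$ with initial value $f_0$. Its graph flows smoothly as a submanifold, but acquires a vertical tangent vector at some time $t\le1$.
\end{thm}

The example is a slightly expanding map of the plane with a very large twist. Its graph stays close to a family of shrinking product tori, whose horizontal circles collapse before their vertical ones. We show that the flow cannot then remain a graph over all planes near the horizontal one.

\begin{proof}
We construct the example for $n=m=2$. The general case follows from Lemma \ref{unique} by adding dummy variables and zero components.

\emph{Step 1. A family of initial values.}
Fix $k\in(0,1)$ with $k^{-2}<\Lambda$. Fix a smooth function $\chi$ which is the identity on $[0,3]$ and constant on $[4,\infty)$. For large $N$ put
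$$u_0(y)=ky\exp\big(iN\chi(k^2|y|^2)\big),\qquad y\in\CC .$$
Constants below do not depend on $N$ unless we say so. The map $u_0$ is regular and is linear outside a disc. It satisfies $\det Du_0=k^2$ and $|Du_0|\le CN$. By the proof of Theorem \ref{area} it has a global regular solution $u_t$, with $|\det Du_t|<1$. Lemma \ref{unique} shows that $u_t(e^{i\vartheta}y)=e^{i\vartheta}u_t(y)$. Applied to limits of translates, it also shows that $Du_t-Du_0\to0$ as $|y|\to\infty$, uniformly for $t\le1$.

Let $M_t=\{(x,y)\in\CC^2:x=u_t(y)\}$, and consider the unitary maps
$$U_\zeta(x,y)=(1+|\zeta|^2)^{-1/2}(x-\zeta y,\ y+\bar\zeta x),\qquad|\zeta|\le\eta:=c_0/N .$$
We have $\det(Du_0-\zeta)=k^2+O(c_0)$ and $\det(I+\bar\zeta Du_0)=1+O(c_0)$. Fix $c_0>0$ small. Then $U_\zeta M_0$ is the graph, over the first factor, of a regular map $f_0^\zeta$ with Jacobian in $(0,\Lambda)$.

We claim that for some $N$ and $\zeta$ the function $\det(Du_t-\zeta)$ has a zero with $t\le1$. This implies the theorem. Indeed, by the behavior at infinity there is then a first such time $t_*>0$. Before $t_*$ the surfaces $U_\zeta M_t$ are the graphs of a regular solution, which is the only solution by Lemma \ref{unique}. Its gradient blows up in a bounded region as $t\to t_*$.

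Suppose, to the contrary, that $\det(Du_t-\zeta)>0$ for all large $N$, all $|\zeta|\le\eta$ and all $t\le1$. On $M_t$, regard $r=|x|$ and $Z=x\bar y$ as functions of $s=|y|^2$. By equivariance,
$$\det(Du_t-\zeta)=\partial_s|x-\zeta y|^2=\partial_s\big(r^2-2\operatorname{Re}(\bar\zeta Z)+|\zeta|^2s\big).$$
In particular $x\ne\zeta y$ for $s>0$. Letting $\zeta$ vary, we obtain for $s>0$
\begin{equation}\label{obst}
r>\eta\sqrt s,\qquad r_s>0,\qquad2\eta|Z_s|\le2rr_s+\eta^2 .
\end{equation}
So $\sigma=N^{-1}\arg Z$ has a continuous branch with initial value $\chi(r^2)$, and
\begin{equation}\label{phase}
|\sigma_s|\le\frac{|Z_s|}{Nr\sqrt s}\le\frac{r_s}{c_0\sqrt s}+\frac1{2Ns}.
\end{equation}

\emph{Step 2. Reduction to a space curve.}
We use the Hopf map
$$X=(Z,\xi)\in\CC\times\R,\qquad\xi=\tfrac12(s-r^2),\qquad|X|=\tfrac12(s+r^2).$$
Lotay--Oliveira \cite{LO} used this reduction for circle-invariant Lagrangian flows. The orbits have length $2\pi\sqrt{2|X|}$, and the Hopf map stretches vectors orthogonal to them by $\sqrt{2|X|}$. So the area of an invariant surface is $2\pi$ times the length of its image. Comparing first variations, we see that the image of $M_t$ moves with normal velocity $2|X|X''$, where $'$ denotes the derivative by arc length.

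Since $2\xi_s=1-\det Du_t>0$, this curve is a graph over $\xi\in[0,\infty)$. In the coordinates $(\xi,t)$ it satisfies $\LL X=0$, where now
$$\LL=\partial_t-\kappa\,\partial_\xi^2,\qquad\kappa=\frac{2|X|}{1+|Z_\xi|^2}.$$
Thus $\LL G(X)=-2|X|\,D^2G(X',X')$ for any smooth function $G$. With $S=|X|+2t$ we get
\begin{equation}\label{red}
\LL S=2(S')^2\in[0,2],\qquad|\sigma'|\le\frac1{N|Z|},\qquad|\LL\sigma|\le\frac{2|X|}{N|Z|^2}.
\end{equation}

Let $b=(k^{-2}-1)/2>0$. The function $r^2-\xi/b$ vanishes at $t=0$ and at $\xi=0$. For fixed $N$ it is $O(\sqrt\xi)$ at infinity, by \eqref{C0}. As $r^2=|X|-\xi$, we have $-2\le\LL(r^2-\xi/b)\le0$. Comparison with $\pm\delta\xi$, $\delta\to0$, yields
\begin{equation}\label{radius}
\xi/b-2t\le r^2\le\xi/b .
\end{equation}
Hence $|Z|\ge r^2\ge\xi/b-2t$, and for $\xi\le3b$ we have $\kappa\le2|X|\le C$ and $2\xi\le s\le C$. Integrating \eqref{phase}, we obtain
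\begin{equation}\label{osc}
|\sigma(\xi_2,t)-\sigma(\xi_1,t)|\le C(d)\big(r(\xi_2,t)+N^{-1}\big)
\end{equation}
whenever $0<d\le\xi_1\le\xi_2\le3b$.

\emph{Step 3. Before the collapse.}
Let $0<t_1\le1$, $2t_1<\sigma_0<3$ and $\xi_0=b\sigma_0$. We show that, as $N\to\infty$,
\begin{equation}\label{tori}
\sigma(\xi_0,t)\to\sigma_0,\qquad r^2(\xi_0,t)\to\sigma_0-2t\qquad\text{uniformly on }[0,t_1].
\end{equation}
Take a compact interval $I\subset(2bt_1,3b)$ centered at $\xi_0$. On $I\times[0,t_1]$ we have $|Z|\ge c>0$, so $|\sigma'|+|\LL\sigma|\le C/N$. By \eqref{osc}, the oscillation of $\sigma(\cdot,t)$ on $I$ is bounded.

Given $\delta>0$, choose $K$ so large that the two functions
$$w=\pm(\sigma-\sigma_0)-K(\xi-\xi_0)^4$$
are at most $\delta$ on $I$ at $t=0$, and attain their maxima over $I$ in the interior at each time. At such a maximum $|Z_\xi|\ge N|Z||\sigma_\xi|\ge4cNK|\xi-\xi_0|^3$. Therefore
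$$\partial_tw\le\LL w\le\frac CN+\frac{CK(\xi-\xi_0)^2}{1+c^2N^2K^2(\xi-\xi_0)^6}\le C(K)N^{-2/3}.$$
So $w\le\delta+o(1)$, which proves the first limit in \eqref{tori}. The same limit, $\sigma\to\xi/b$, then holds at the endpoints of $I$.

Next let $w=S-K(\sigma-\sigma_0)^2$. The function $S$ is bounded. So if $K$ is large, and then $N$ is large, $w(\cdot,t)$ again attains its maximum in the interior of $I$. There $S'=O(K/N)$, and \eqref{red} gives $\partial_tw\le C(K)/N$. At $t=0$ we have $S=(1+b)\sigma$, so $w\le(1+b)\sigma_0+C/K$. Letting $N\to\infty$ and then $K\to\infty$, we find $S(\xi_0,t)\le(1+b)\sigma_0+o(1)$. This says that $r^2(\xi_0,t)\le\sigma_0-2t+o(1)$. With \eqref{radius}, it proves the second limit.

\emph{Step 4. After the collapse.}
Let $\mathcal R=[b/4,b]\times[\frac12,1]$. Given $t_0\in[\frac12,1]$ and a small $\delta>0$, apply \eqref{tori} with $\sigma_0=2t_0+4\delta$ and $t_1=\min\{1,t_0+\delta\}$. For $t_0-\delta\le t\le t_1$, both $r^2$ and $|\sigma-2t|$ are at most $6\delta+o(1)$ at $\xi_0$. The monotonicity of $r$ and \eqref{osc} give
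$$r+|\sigma-2t|\le C\sqrt\delta+o(1)\qquad\text{for }b/4\le\xi\le\xi_0,$$
with $C$ independent of $\delta$. Since $\xi_0>b$, and finitely many such time intervals cover $[\frac12,1]$, we conclude that
\begin{equation}\label{cavity}
Z\to0,\qquad\sigma\to2t\qquad\text{uniformly on }\mathcal R .
\end{equation}

Put $\nu=\eta b/4$. By \eqref{obst}, $|Z|>\eta s\ge2\nu$ on $\mathcal R$. Consider
$$\Phi=\nu\arg Z+|Z|+\nu^2/|Z| .$$
In the polar orthonormal frame, its Hessian with respect to $Z$ is
$$\begin{pmatrix}2\nu^2|Z|^{-3}&-\nu|Z|^{-2}\\-\nu|Z|^{-2}&|Z|^{-1}-\nu^2|Z|^{-3}\end{pmatrix},$$
which is positive definite for $|Z|\ge2\nu$. Hence $\LL\Phi\le0$ on $\mathcal R$. Choose $\beta>0$, independent of $N$, with $2\beta\kappa<1$ on $\mathcal R$. Then
$$w=\frac{\Phi}{N\nu}-t-\beta(\xi-b/2)^2$$
satisfies $\LL w<0$, so it attains its maximum on the parabolic boundary of $\mathcal R$. But $N\nu=c_0b/4$ is fixed, and \eqref{cavity} shows that $w\to t-\beta(\xi-b/2)^2$ uniformly. This limit has its only maximum at $(b/2,1)$, which is not on the parabolic boundary. The contradiction proves the claim of Step 1.
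\end{proof}

\end{document}
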